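\documentclass[12pt,english]{smfart}

\usepackage{smfthm}
\usepackage{amssymb}

\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\Zp}{\mathbf{Z}_p}
\newcommand{\Qpbar}{\overline{\mathbf{Q}}_p}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\gn}{\mathfrak{n}}
\newcommand{\gN}{\mathfrak{N}}
\newcommand{\ga}{\mathfrak{a}}
\newcommand{\gb}{\mathfrak{b}}
\newcommand{\gk}{\mathfrak{k}}
\newcommand{\gm}{\mathfrak{m}}
\newcommand{\gq}{\mathfrak{q}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\cyc}{\chi_{\mathrm{cyc}}}
\newcommand{\drig}{\mathrm{D}_{\mathrm{rig}}}
\newcommand{\dcris}{\mathrm{D}_{\mathrm{cris}}}
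\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\unr}{\operatorname{unr}}
\newcommand{\Frob}{\operatorname{Frob}}
\newcommand{\diam}[1]{\langle #1 \rangle}
\newcommand{\smat}[1]{\left(\begin{smallmatrix} #1 \end{smallmatrix}\right)}


\title{Hilbert modular forms with local complex multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{11F33, 11F41, 11F80, 11F85}

\keywords{Hilbert modular forms, Lehmer's question, Greenberg's question, companion forms, $(\varphi,\Gamma)$-modules, Hida families, forms of weight one}

\begin{document}

\begin{abstract}
Fix a totally real field, a prime $p$ and a level. We prove that only finitely many Hilbert newforms of parallel weight without complex multiplication have a Galois representation which is potentially abelian at all places above $p$. No hypothesis is made on $p$ or on the residual representations. When $p$ splits completely, it follows that only finitely many of these newforms have vanishing Hecke eigenvalues at all places above $p$.
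\end{abstract}

\maketitle

\tableofcontents

\setlength{\baselineskip}{18pt}

\section*{Introduction}

The $p$-adic Galois representation of a newform with complex multiplication is induced from a character, so its restriction to a decomposition group above $p$ is split or induced. Two well known questions ask how far the converse holds. The first one, due to Greenberg, is whether a form of weight at least $2$ whose representation splits at $p$ must have CM. Ghate and Vatsal showed in \cite{GV} that there are only finitely many exceptions in a Hida family, and this was extended in \cite{BGV} to totally real fields in which $p$ splits completely; both papers make assumptions on the residual representation. The second one is a vertical version of Lehmer's question: how often does $a_p$ vanish when the level is fixed and the weight varies? A form with $a_p=0$ is locally induced. Calegari and Talebizadeh Sardari proved in \cite{CS} that over $\QQ$, for $p>2$, there are only finitely many such forms of even weight without CM. As they explain, the restrictions on $p$ and on the weight come from the hypotheses of modularity lifting theorems.

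In this article we prove finiteness in the split and the induced cases at once, over every totally real field and for every prime. The proof uses no modularity lifting theorem.

Let $F$ be a totally real field of degree $d$. Our Hilbert newforms have arbitrary character and weight $k=(k_\tau)_\tau$, where the $k_\tau$ are at least $2$ and have the same parity. We say that a newform $f$ is \emph{locally CM at $p$} if for every place $v \mid p$ of $F$, some open subgroup of $G_{F_v}$ has abelian image under $\rho_f : G_F \to \GL_2(\Qpbar)$.

\begin{enonce*}{Theorem A}
Let $p$ be a prime and let $\gn$ be a nonzero ideal of $\OO_F$. Only finitely many non-CM newforms of level $\gn$ and parallel weight are locally CM at $p$.

In particular, if $p$ splits completely in $F$ and is prime to $\gn$, then only finitely many non-CM newforms $f$ of level $\gn$ and parallel weight satisfy $a_v(f)=0$ for all $v \mid p$.
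\end{enonce*}

For $F=\QQ$, this includes the odd weights and the prime $2$, which were left open in \cite{CS}. Exceptions do exist, as non-CM elliptic curves with supersingular reduction show. Theorem A is the case $s=1$ of the following estimate (theorem \ref{count}).

\begin{enonce*}{Theorem B}
If $\Xi$ is a subgroup of $\ZZ^d$ of rank $s \geq 1$, then the number of non-CM newforms of level $\gn$ which are locally CM at $p$, and whose weight satisfies $(k_\tau-1)_\tau \in \Xi$ and $\max k_\tau \leq X$, is $O(X^{s-1})$.
\end{enonce*}

Taking $\Xi=\ZZ^d$ gives $O(X^{d-1})$ forms, out of a total of order $X^{2d}$. Over $\QQ$, we can also let the level grow at $p$, so that all supercuspidal types are covered (theorem \ref{overq}).

\begin{enonce*}{Theorem C}
Let $N$ be prime to $p$. Up to twist, only finitely many non-CM elliptic newforms of weight $k \geq 2$ and level $Np^n$, with $k$ and $n$ arbitrary, are locally CM at $p$.
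\end{enonce*}

The proofs have two steps. After a base change, the local representations are sums of two characters. These are in general not ordinary in the classical sense, and the first step (theorem \ref{companion}) is to show that the form nevertheless occurs in Hida's nearly ordinary Hecke algebra, for each ordering of the characters. Over $\QQ$, such companion forms were constructed by Breuil and Emerton \cite{BE} and by Bergdall \cite{Bgd}; see \cite{Hsu} for the link with the ramification of Hilbert eigenvarieties. For unitary groups they were constructed by Ding \cite{Din} and by Breuil, Hellmann and Schraen \cite{BHS}, under Taylor--Wiles hypotheses and for distinct Frobenius eigenvalues. We follow Ding in treating one embedding at a time and in comparing a partially de Rham family with a family of fixed weight. We replace patching by a direct computation of periods, close to those of Kisin \cite{Kis} and Liu \cite{Liu}. We must also allow equal Frobenius eigenvalues, since this is what $a_v=0$ becomes after base change. In that case we use the fact, going back to Coleman and Edixhoven \cite{CE}, that the operator $U_p$ is not semisimple.

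The second step (theorem \ref{thin}) follows the method of \cite{GV}, also used in \cite{CS} and, after a quadratic base change, by Conti \cite{Con}. If there were too many forms, we could interpolate them and specialize to weight one. There the companion forms glue, by a theorem of Pilloni and Stroh \cite{PS}, and we get too many representations with finite image.

Our bounds are not effective, and they do not answer Greenberg's question for an individual form. Nor do we prove finiteness when all non-parallel weights are allowed, because these could lie on a $p$-adic curve which avoids the points of weight one. Can such a curve carry a family without CM?

\section{Overconvergent quaternionic forms}\label{forms}

Class field theory is normalized so that uniformizers correspond to geometric Frobenius elements $\Frob_v$, and the cyclotomic character $\cyc$ has Sen weight $1$. We denote by $E$ a sufficiently large finite extension of $\Qp$ and by $\OO$ its ring of integers.

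Let $L$ be a totally real field of even degree. Let $\Sigma$ be the set of embeddings $L \to E$ and let $\Sigma_w$ be the set of those inducing the place $w \mid p$. We fix uniformizers $\varpi_w$ and put $\OO_p = \prod_{w \mid p} \OO_w$. A character $\delta$ of $\OO_p^\times$ or of $\prod_{w \mid p} L_w^\times$ is \emph{algebraic} if it is a product $\prod_\tau \tau^{\wt_\tau(\delta)}$ with integer exponents, and \emph{locally algebraic} if this holds near $1$.

By a \emph{cusp form} over $L$, we mean a regular algebraic cuspidal automorphic representation $\pi$ of $\GL_2$ over $L$. Its Galois representation $\rho_\pi$ is normalized so that $\Frob_v$ has characteristic polynomial $X^2-T_vX+q_vS_v$. It is absolutely irreducible. It is de Rham above $p$, with distinct weights at each $\tau$, and compatible with the local Langlands correspondence there \cite{Ski}. If $\pi$ does not have CM, then $\rho_\pi$ is not induced, so that the Zariski closure of its image contains $\SL_2$.

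Let $B$ be the quaternion algebra over $L$ ramified exactly at the infinite places, and let $B_f$ be its ring of finite adeles. Fix an ideal $\gN$ prime to $p$ and let $U^p = U_1(\gN)$ be the corresponding tame level. Fix also a continuous $\OO^\times$-valued character $\psi$ of $\mathbf{A}_{L,f}^\times/L^\times$ which is locally algebraic at $p$.

Let $\delta$ be a locally algebraic character of $\OO_p^\times$. Write $\delta^2 \psi^{-1} = \eps \prod_\tau \tau^{n_\tau}$ on $\OO_p^\times$, and choose $r \geq 1$ such that $\eps$ is trivial on each $1+\varpi_w^r \OO_w$. If $S \subset \Sigma$ contains every $\tau$ with $n_\tau<0$, let $\calF_S(\delta)$ be the space of those elements of the Tate algebra $E\diam{z_\tau : \tau \in \Sigma}$ which are polynomials of degree at most $n_\tau$ in $z_\tau$ for all $\tau \notin S$. Consider the matrices $\gamma = \smat{a & b \\ c & d}$ over $\OO_p$ with $b_w \in \varpi_w^r\OO_w$, $d \in \OO_p^\times$ and $\det \gamma_w \neq 0$ for all $w$. They form a monoid, whose group of units we call $I = \prod I_w$, and they act on the left on $\calF_S(\delta)$ by
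\begin{equation}\label{action}
(\gamma P)(z) = \delta({\det}^0 \gamma)^{-1} \eps(d) \prod_\tau (b_\tau z_\tau + d_\tau)^{n_\tau} \cdot P\left( \Big( \frac{a_\tau z_\tau + c_\tau}{b_\tau z_\tau + d_\tau} \Big)_\tau \right).
\end{equation}
Here $a_\tau = \tau(a)$ and so on, and $\det^0 \gamma \in \OO_p^\times$ is obtained from $\det \gamma$ by removing the powers of the $\varpi_w$.

\begin{defi}
We denote by $\calM_S(\delta)$ the space of functions $\phi : B^\times \backslash B_f^\times / U^p \to \calF_S(\delta)$ with central character $\psi$ such that $\phi(gu) = u^{-1} \phi(g)$ for $u \in I$.
\end{defi}

This Banach space carries the operators $T_v$ and $S_v$ for $v \nmid \gN p$, and the operators
\[ (U_w \phi)(g) = \sum_{b \in \varpi_w^r\OO_w/\varpi_w^{r+1}\OO_w} \smat{\varpi_w & b \\ 0 & 1} \cdot \phi\left(g \smat{\varpi_w & b \\ 0 & 1}\right) \]
for $w \mid p$. They commute and have norm at most $1$. A product of operators $U_w$ is compact as soon as it involves every $w$ such that $S \cap \Sigma_w \neq \emptyset$. We refer to \cite{Buz} for these facts.

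\begin{lemm}\label{theta}
If $\tau \in S \cap \Sigma_w$ and $n_\tau \geq 0$, then $\theta_\tau = (\partial/\partial z_\tau)^{n_\tau+1}$ defines a map $\calM_S(\delta) \to \calM_S(\delta \tau^{-n_\tau-1})$ with kernel $\calM_{S \setminus \{\tau\}}(\delta)$. It satisfies $\theta_\tau U_w = \tau(\varpi_w)^{n_\tau+1} U_w \theta_\tau$ and commutes with the other operators. It kills the generalized eigenvectors of $U_w$ whose eigenvalue has valuation less than $(n_\tau+1)\val(\varpi_w)$.
\end{lemm}

\begin{proof}
The first two assertions follow from Bol's identity: the $(n+1)$-th derivative of $(bz+d)^n P(\frac{az+c}{bz+d})$ is $(ad-bc)^{n+1}(bz+d)^{-n-2} P^{(n+1)}(\frac{az+c}{bz+d})$. The last one holds because $U_w$ has norm at most $1$ on the target.
\end{proof}

If all the $n_\tau$ are nonnegative, then $\calM_\emptyset(\delta)$ is a space of classical forms, and $U_w$ is described by Jacquet modules. Indeed, let $\Pi$ be an admissible smooth representation of $\GL_2(L_w)$, and consider the subspace on which $I_w$ acts through a given character of its diagonal entries. The part of that subspace on which $U_w$ is invertible is isomorphic to the corresponding isotypic part of the Jacquet module of $\Pi$ \cite[\S 4.1]{Cas}. It is therefore an exact functor of $\Pi$. Call an irreducible $\Pi$ \emph{singular} if it is the normalized induction of two equal characters. The Jacquet module of a singular representation is a nonsplit extension of a character by itself, and that character occurs for no other irreducible $\Pi$. The Jacquet modules of the other irreducible representations are semisimple.

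Combined with the Jacquet--Langlands correspondence and local-global compatibility, this gives the following standard dictionary. We write $\drig$ for the functor to $(\phi,\Gamma)$-modules over the Robba ring.

\begin{prop}\label{classical}
Suppose that $n_\tau \geq 0$ for all $\tau$.
\begin{enumerate}
\item The $T_v$ and $S_v$ act semisimply on $\calM_\emptyset(\delta)$. So does $U_w$ on its generalized eigenspace for $u \neq 0$, unless $2\val(u) = \sum_{\tau \in \Sigma_w}(n_\tau+1)\val(\varpi_w)$.
\item Take an eigenform in $\calM_\emptyset(\delta)$ with nonzero $U_w$-eigenvalues $u_w$, and extend $\delta$ by $\delta(\varpi_w)=u_w$. Its Galois representation $\rho$ is de Rham at $w$, with Sen weights $\wt_\tau(\delta)$ and $\wt_\tau(\delta)-n_\tau-1$, and $H^0(\drig(\rho|_{G_{L_w}})(\delta^{-1})) \neq 0$.
\item Let $\pi$ be a cusp form of tame level $\gN$ with $\det \rho_\pi = \psi\cyc^{-1}$ and $\rho_\pi|_{G_{L_w}} = \chi_{1,w} \oplus \chi_{2,w}$ for all $w \mid p$. Suppose that $\delta$ is the product of $\chi_1 = \prod \chi_{1,w}$ by an algebraic character, and that $\wt_\tau(\delta)$ is the larger weight of $\rho_\pi$ for all $\tau$. Then $\pi$ gives an eigenform in $\calM_\emptyset(\delta)$ with $U_w$-eigenvalues $\delta(\varpi_w)$. The representation $\pi_w$ is singular if $\chi_{1,w}/\chi_{2,w}$ is algebraic.
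\end{enumerate}
\end{prop}

We finish with Hida's algebra. Let $\calT = \OO_p^\times \times \OO_p^\times$ be the diagonal torus and let $N_0$ be the upper unipotent subgroup of $\GL_2(\OO_p)$. Let $\TT(L,\gN)$ be the closed $\OO$-algebra generated by $\calT$ and the $T_v$, $S_v$ and $U_w$, acting on the ordinary part of the space of continuous functions $B^\times \backslash B_f^\times / U^p N_0 \to \OO$. The central character is not fixed here. By \cite{Hid}, $\TT(L,\gN)$ is finite over $\OO[\![\calT]\!]$.

\begin{defi}
Let $\rho : G_L \to \GL_2(\Qpbar)$ be continuous, and let $\chi_i = (\chi_{i,w})_{w \mid p}$ for $i=1,2$ be characters such that $\tr \rho|_{G_{L_w}} = \chi_{1,w}+\chi_{2,w}$. We say that $(\rho,\chi_1,\chi_2)$ \emph{occurs in} $\TT(L,\gN)$ if there is a continuous homomorphism $\TT(L,\gN) \to \Qpbar$ with
\[ T_v \mapsto \tr \rho(\Frob_v), \quad q_vS_v \mapsto \det \rho(\Frob_v), \quad U_w \mapsto \chi_{1,w}(\varpi_w), \]
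which sends $(x,y) \in \calT$ to $\chi_1(x) \cdot \chi_2\cyc(y)$. A \emph{reordering} of $(\chi_1,\chi_2)$ is obtained by exchanging $\chi_{1,w}$ and $\chi_{2,w}$ for $w$ in some set of places.
\end{defi}

\begin{lemm}\label{tohida}
An eigenform $\phi \in \calM_S(\delta)$ whose $U_w$-eigenvalues are all units defines a homomorphism $\TT(L,\gN) \to E$ with the same eigenvalues, which sends $(x,y) \in \calT$ to $\delta(x) \cdot \psi\delta^{-1}(y)$.
\end{lemm}

\begin{proof}
The function $\Phi(g) = \phi(g)(0)$ is continuous. It is invariant under the upper unipotent part of $I$, transforms under $\calT$ as stated, and has the same eigenvalues as $\phi$. If $\Phi=0$, then translating by the lower unipotent part of $I$ shows that each $\phi(g)$ vanishes at $(\tau(c))_\tau$ for all $c \in \OO_p$. These points are Zariski dense in the polydisc, so $\phi=0$. Hence $\Phi \neq 0$, and its right translate by $\prod_w \smat{\varpi_w^{-r} & 0 \\ 0 & 1}$ is an ordinary eigenfunction fixed by $N_0$.
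\end{proof}

\section{Interlude: periods in a family}\label{periods}

In this section $K$ is a finite extension of $\Qp$ with uniformizer $\varpi$, we put $K_n = K(\mu_{p^n})$ and $\Gamma = \Gal(K_\infty/K)$, and $\sigma : K \to E$ is an embedding. If $A$ is an affinoid $E$-algebra, $\calR_A$ is the Robba ring of $K$ with coefficients in $A$, and $\calR_A(\delta)$ is the $(\phi,\Gamma)$-module attached to a character $\delta : K^\times \to A^\times$. We use the following facts from \cite[\S\S 3.2, 4.4, 6.2]{KPX}.

The cohomology of a $(\phi,\Gamma)$-module $D$ over $\calR_A$ is computed by a complex $P^0 \to P^1 \to P^2$ of finite projective $A$-modules, compatibly with base change. Up to a unit, the period $t$ is a product of elements $t_\tau$ indexed by the embeddings of $K$, and $t_\tau \calR_E \simeq \calR_E(\tau)$. The space $H^0(\calR_E(\delta))$ is zero unless $\delta = \prod_\tau \tau^{-j_\tau}$ with all $j_\tau \geq 0$, in which case it is spanned by $\prod_\tau t_\tau^{j_\tau}$.

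Finally, fix $N \geq 1$. For $n \gg 0$, let $D_n$ be the $\sigma$-component of $\mathrm{D}^+_{\mathrm{dif},n}(D)/t^N$. It is a finite projective $K_n \otimes_{K,\sigma} A$-module with a semilinear action of $\Gamma$, whose derivative $\nabla$ is linear. We have $D_{n+1} = K_{n+1} \otimes_{K_n} D_n$ and $H^0(D/t_\sigma^N D) = \varinjlim D_n^\Gamma$. The $\Gamma$-module $D_n$ is unchanged when $D$ is twisted by an unramified character.

\begin{prop}\label{period}
Let $A_0 \subset A$ be a finite extension of reduced affinoid algebras, and let $h \in A_0$ be a nonzerodivisor of $A$. Let $V$ be a representation of $G_K$ of rank $2$ over $A_0$, let $\delta : K^\times \to A^\times$ be a continuous character with $\delta(\OO_K^\times) \subset A_0$, and put $D = \drig(V \otimes A)(\delta^{-1})$. Let $N>m \geq 1$ be integers, and assume the following.
\begin{enumerate}
\item At every $z \in \Sp A$, we have $\val(\delta_z(\varpi)) < N \val(\varpi)$, and $|2h(z)|<|j|$ for $1 \leq j \leq N$.
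\item There is a Zariski dense subset $Z$ of $\Sp A$ such that if $z \in Z$, then $h(z) \neq 0$, the $\sigma$-Sen weights of $D_z$ are $0$ and $-m-2h(z)$, and $H^0(D_z) \neq 0$.
\item There is an ideal $\gk$ of $A_0$, contained in $hA$, such that $A_0/\gk$ is reduced and has a Zariski dense set of points at which $h=0$, $\delta|_{\OO_K^\times}$ is locally algebraic and $V$ is de Rham.
\end{enumerate}
Then for every $z \in \Sp A$, there exists $s \in H^0(D)$ whose image in $D_z$ is not divisible by $t_\sigma$.
\end{prop}

\begin{proof}
Let $\delta_0$ agree with $\delta$ on $\OO_K^\times$ and send $\varpi$ to $1$. Put $D' = \drig(V)(\delta_0^{-1})$, so that $D_n = D'_n \otimes_{A_0} A$. By (2), the $\sigma$-Sen polynomial of $D'$ is $X(X+m+2h)$. The characteristic polynomial of $\nabla$ on $D'_n$ is therefore
\[ \prod_{j=0}^{N-1} (X-j)(X-j+m+2h). \]
By (1), its factor $X(X+2h)$ is coprime to the complementary factor. It cuts out a $\Gamma$-stable direct summand $W$ of rank $2$, which contains the kernel of $\nabla$ after any base change. Reduction modulo $t$ gives an exact sequence
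\[ 0 \to W_2 \to W \to W_1 \to 0, \]
where $W_1$ is the rank one direct summand of $D'_n/t$ on which $\nabla=0$, and $\nabla=-2h$ on $W_2$.

At the points of (3), $D'$ is de Rham. Hence $\nabla$ is semisimple there, and it is zero on the fibre of $W$. It follows that $\nabla W \subset \gk W$. On $W_A = W \otimes_{A_0} A$ we can then write $\nabla = h \nabla'$, and $\nabla(\nabla+2h)=0$ gives $\nabla'(\nabla'+2)=0$. The operator $\nabla'$ is $0$ on $W_1 \otimes A$ and $-2$ on $W_2 \otimes A$. Therefore $\ker \nabla = \ker \nabla'$ is a direct summand of $W_A$ which maps isomorphically onto $W_1 \otimes A$.

An open subgroup of $\Gamma$ acts trivially on $\ker \nabla$. By Galois descent, for $n \gg 0$ we have $\ker \nabla = K_n \otimes_K Y$, where $Y = H^0(D/t_\sigma^N D)$. So $Y$ is an invertible $A$-module, and at each $z \in \Sp A$ some element of $Y$ is nonzero in $D_z/t_\sigma D_z$. If $h(z) \neq 0$, then $\nabla$ and $\nabla'$ have the same kernel on the fibre at $z$, so that $H^0(D_z/t_\sigma^N D_z)$ has dimension $1$.

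It remains to show that the connecting map $\partial : Y \to H^1(t_\sigma^N D)$ is zero. For every $z$ we have $H^0(t_\sigma^N D_z)=0$. Indeed, a nonzero element would embed $\calR(\delta_z\sigma^{-N})$, which has negative slope by (1), in the \'etale module $\drig(V_z)$. If $P^\bullet$ computes the cohomology of $t_\sigma^N D$, then $P^0 \to P^1$ is thus injective on every fibre. Its cokernel $P$ is projective and contains $H^1(t_\sigma^N D)$, and the fibre $P_z$ contains $H^1(t_\sigma^N D_z)$.

If $z \in Z$, then the nonzero space $H^0(D_z)$ injects into the line $H^0(D_z/t_\sigma^N D_z)$, so the connecting map at $z$ is zero. Every element of $\partial(Y) \subset P$ therefore vanishes on $Z$, and is zero because $A$ is reduced.
\end{proof}

\begin{lemm}\label{unram}
Let $A$ be a finite local $E$-algebra and let $\unr(u)$ be the unramified character sending $\varpi$ to $u \in A^\times$. If $\calR_A(\unr(u))[1/t]$ contains an element fixed by $\phi$ and $\Gamma$ whose reduction modulo the maximal ideal of $A$ is nonzero, then $u=1$.
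\end{lemm}

\begin{proof}
Let $K'$ be the maximal unramified subextension of $K$ and let $f = [K':\Qp]$. Since $\calR_{\Qp}[1/t]^\Gamma = K'$, the $\Gamma$-invariants form a free $K' \otimes_{\Qp} A$-module of rank $1$, on which $\phi^f = u$. Our element lies in this free $A$-module, has nonzero reduction, and is killed by $u-1$.
\end{proof}

\section{Construction of the companion forms}\label{comp}

We return to the notation of \S \ref{forms}.

\begin{theo}\label{companion}
Let $\pi$ be a cusp form over $L$ of tame level $\gN$ such that $\rho_\pi|_{G_{L_w}} = \chi_{1,w} \oplus \chi_{2,w}$ for all $w \mid p$. Then $(\rho_\pi,\chi_1,\chi_2)$ occurs in $\TT(L,\gN)$.
\end{theo}

The hypothesis is symmetric, so the theorem applies to every reordering. Put $\psi = \cyc \det \rho_\pi$ and let $m_\tau \geq 1$ be the difference between the two weights of $\rho_\pi$ at $\tau$. Let $C$ be the set of those $\tau$ at which $\chi_1$ has the smaller weight. For $S \subset C$, put
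\[ \delta^S = \chi_1 \cdot \prod_{\tau \in C \setminus S} \tau^{m_\tau}. \]
For this character, $n_\tau = m_\tau-1$ if $\tau \notin S$ and $n_\tau = -m_\tau-1$ if $\tau \in S$. Let $x_S$ be the system of eigenvalues which agrees with $\pi$ away from $p$ and sends $U_w$ to $\delta^S(\varpi_w)$.

By (3) of proposition \ref{classical}, $x_\emptyset$ occurs in $\calM_\emptyset(\delta^\emptyset)$. Since $\delta^C = \chi_1$ takes unit values, lemma \ref{tohida} shows that the theorem holds if $x_C$ occurs in $\calM_C(\delta^C)$. It is therefore a consequence of the following proposition.

\begin{prop}\label{step}
Let $S \subset C$, let $\sigma \in C \setminus S$ and put $S' = S \cup \{\sigma\}$. If $x_S$ occurs in $\calM_S(\delta^S)$, then $x_{S'}$ occurs in $\calM_{S'}(\delta^{S'})$.
\end{prop}

Let $w$ be the place induced by $\sigma$. We first put $x_S$ in a family. Let $\Omega$ be a small closed polydisc around $0$ with coordinates $(h_\tau)_{\tau \in S'}$, and let $\ga$ be the ideal which they generate. Put
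\[ \delta = \delta^S \cdot \prod_{\tau \in S'} \tau^{h_\tau} \quad \text{on $\OO_p^\times$,} \]
where $y^h = \exp(h \log y)$. Formula \eqref{action}, with $n_\tau+2h_\tau$ in place of $n_\tau$ for $\tau \in S'$, defines a Banach $\OO(\Omega)$-module $\calM = \calM_{S'}(\delta)$. It is a direct summand of a finite sum of copies of $\OO(\Omega) \widehat{\otimes} \calF_{S'}(\delta^S)$. Its fibre at $0$ is $\calM_{S'}(\delta^S)$, which contains $\calM_S(\delta^S)$.

By the Riesz theory of \cite{Buz}, after shrinking $\Omega$ there is a finite projective Hecke-stable direct summand $M \neq 0$ of $\calM$, on which all the operators $U_{w'}$ are invertible, such that $M/\ga M$ is the generalized eigenspace of $x_S$ in $\calM_{S'}(\delta^S)$. Let $A_0 \subset \End_{\OO(\Omega)}(M)$ be the $\OO(\Omega)$-algebra generated by the $T_v$ and $S_v$, and put
\[ A = \{ a \in A_0[U_w][1/h_\sigma] : aM \subset M \}. \]
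Both algebras are commutative, and finite and torsion-free over $\OO(\Omega)$. The algebra $A_0$ has a unique maximal ideal $\gm$ above $\ga$. We extend $\delta$ to $L_w^\times$ by $\delta(\varpi_w) = U_w \in A^\times$.

Call a point of $\Omega$ \emph{good} if its coordinates are sufficiently large and sufficiently divisible positive integers, so that in particular $y^{h_\tau}$ has its usual meaning. Good points are Zariski dense. The argument for the next lemma is Chenevier's \cite{Ch2}.

\begin{lemm}\label{reduced}
The algebra $A$ is reduced. Its points above good points of $\Omega$ are classical and Zariski dense.
\end{lemm}

\begin{proof}
The eigenvalues of the $U_{w'}$ on the fibres of $M$ have bounded valuations. By lemma \ref{theta}, the fibre at a good point consists of classical forms. Since $h_\sigma$ is large, (1) of proposition \ref{classical} shows that $A_0[U_w]$ acts semisimply on it. A nilpotent element of $A_0[U_w]$ is thus zero on a Zariski dense set of fibres, and is zero. Hence $A$ is reduced. An element of $A$ which vanishes above all good points has characteristic polynomial a power of $X$ on $M$, so it is nilpotent and hence zero.
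\end{proof}

After shrinking $\Omega$, the traces of the Galois representations at these points interpolate to a pseudocharacter with values in $A_0$ \cite[\S 7.1]{Ch1}. Since $\rho_\pi$ is absolutely irreducible, after shrinking again it is the trace of a representation $V$ of rank $2$ over $A_0$, and $V/\gm V = \rho_\pi$ \cite[lemma 4.3.7]{BC}.

From now on we assume that $x_{S'}$ does not occur in $\calM_{S'}(\delta^{S'})$, and we look for a contradiction.

\begin{lemm}\label{killed}
The operator $\theta_\sigma$ kills $M/h_\sigma M$.
\end{lemm}

\begin{proof}
Over the polydisc $\Omega' = \{h_\sigma=0\}$, the operator $\theta_\sigma$ maps $\calM/h_\sigma\calM$ to the analogous family $\calM'$ whose fibre at $0$ is $\calM_{S'}(\delta^{S'})$. Suppose that the image of $M/h_\sigma M$ is nonzero, and take the largest $j$ such that it lies in $\ga^j \calM'$. We get a nonzero map from $M/\ga M$ to $\ga^j\calM'/\ga^{j+1}\calM'$, which is a finite sum of copies of $\calM_{S'}(\delta^{S'})$. By lemma \ref{theta}, its image contains an eigenvector for $x_{S'}$, contrary to our assumption.
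\end{proof}

\begin{lemm}\label{section}
Let $D = \drig(V|_{G_{L_w}} \otimes A)(\delta^{-1})$. If $\Omega$ is small enough, then for every $z \in \Sp A$ there exists $s \in H^0(D)$ whose image in $D_z$ is not divisible by $t_\sigma$.
\end{lemm}

\begin{proof}
We apply proposition \ref{period} with $K = L_w$, $h = h_\sigma$ and $m = m_\sigma$. Condition (1) holds if we first choose $N$ large and then shrink $\Omega$. Condition (2) follows from lemma \ref{reduced} and (2) of proposition \ref{classical}.

For (3), let $\gk$ be the annihilator of $M/h_\sigma M$ in $A_0$. It lies in $h_\sigma A$ by the definition of $A$. The fibre of $M/h_\sigma M$ at a good point of $\Omega'$ is killed by $\theta_\sigma$ by lemma \ref{killed}, and by the $\theta_\tau$ for $\tau \in S$ by lemma \ref{theta}. So it consists of classical forms, on which $A_0$ acts semisimply. As in lemma \ref{reduced}, $A_0/\gk$ is reduced and has a Zariski dense set of classical points. If $S$ is empty, then $\Omega'$ is a single point, which counts as good.
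\end{proof}

\begin{proof}[Proof of proposition \ref{step}]
Let $z$ be a point of $\Sp A$ above $\gm$. We have $\delta_z = \delta^S$, so that
\[ D_z = \calR(\chi_{1,w}/\delta^S) \oplus \calR(\chi_{2,w}/\delta^S). \]
The $H^0$ of the first summand is spanned by the product of the $t_\tau^{m_\tau}$ for $\tau \in (C \setminus S) \cap \Sigma_w$, which is divisible by $t_\sigma$. By lemma \ref{section}, the $H^0$ of the second summand is nonzero. Hence $\chi_{2,w}/\delta^S$ is algebraic with nonpositive weights. Its weight at an element $\tau$ of $S \cap \Sigma_w$ would be $m_\tau>0$, so $S \cap \Sigma_w$ is empty. Moreover $\chi_{1,w}/\chi_{2,w}$ is algebraic, so $\pi_w$ is singular. We now compute the action of $U_w$ on $M/\gm M$ in two ways.

Let $A'$ be a local factor of the finite $E$-algebra $A/\gm A$, and let $u \in A'$ be the image of $\delta^S(\varpi_w)/U_w$. The representation $V \otimes A' = \rho_\pi \otimes_E A'$ is constant. The modules attached to algebraic characters become trivial when $t$ is inverted, so
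\[ (D \otimes_A A')[1/t] \simeq \calR_{A'}(\unr(u))[1/t]^{\oplus 2}. \]
By lemma \ref{section}, this module has an invariant element with nonzero reduction, and lemma \ref{unram} gives $u=1$. This holds for every $A'$, so $U_w-\delta^S(\varpi_w) \in \gm A$. Since $A$ preserves $M$, the operator $U_w$ acts by a scalar on $M/\gm M$.

On the other hand, by lemma \ref{killed}, $M/\ga M$ is the generalized eigenspace of $x_S$ in $\calM_S(\delta^S)$. As $S \cap \Sigma_w$ is empty, the coefficients at $w$ form an algebraic representation of $\GL_2(L_w)$, twisted by a finite order character of $I_w$. Take forms with these algebraic coefficients and arbitrary level at $w$, leaving the other places unchanged. Let $\Pi$ be the generalized eigenspace of $x_S$ in this space for all the operators other than $U_w$. It is a smooth representation of $\GL_2(L_w)$ with a central character. It is admissible because $\prod_{w' \neq w} U_{w'}$ is compact at each level.

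By the discussion before proposition \ref{classical}, we have $M/\ga M = J(\Pi)$, where $J$ is the exact functor which takes the generalized eigenspace of the Jacquet module for the character occurring in that of $\pi_w$. Hence $M/\gm M = J(\Pi/\gm\Pi)$, and this is nonzero by Nakayama's lemma. Some irreducible subquotient of $\Pi/\gm\Pi$ then has nonzero image under $J$, and it can only be $\pi_w$. But $\pi_w$ is singular, so $U_w$ is not a scalar on the subquotient $J(\pi_w)$ of $M/\gm M$. This is a contradiction.
\end{proof}

\section{Specialization to weight one}\label{wtone}

We use the following gluing theorem. It is due to Buzzard and Taylor \cite{BT} over $\QQ$, to Kassaei \cite{Kas} when $p$ is unramified, and to Pilloni and Stroh \cite{PS} for every totally real field and every $p$; see also \cite{Sas}.

\begin{theo}\label{gluing}
For each $w \mid p$, let $\alpha_w \neq \beta_w$ be two $p$-adic units. Suppose given, for each set $J$ of places above $p$, a normalized overconvergent cuspidal Hilbert eigenform $f_J$ of parallel weight one and level $\Gamma_1(\gN) \cap \Gamma_0(p)$. Suppose that the $f_J$ have the same eigenvalues away from $p$, and that $U_w$ acts on $f_J$ by $\alpha_w$ if $w \notin J$ and by $\beta_w$ if $w \in J$. Then their eigenvalues away from $p$ are those of a classical form of weight one.
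\end{theo}

This is the geometric part of \cite{PS}, in which the residual representation plays no role. Their classicality criterion applies to the linear combination of the $f_J$ whose Euler factor at each $w \mid p$ is $((1-\alpha_wX)(1-\beta_wX))^{-1}$. That form, and its images under all products of distinct partial Frobenius operators, lie in the span of the $f_J$ and so have finite slope.

\begin{coro}\label{finite}
Let $\rho : G_L \to \GL_2(\Qpbar)$ be semisimple, with $\tr \rho|_{G_{L_w}} = \chi_{1,w}+\chi_{2,w}$ for all $w \mid p$, where $\chi_{1,w}$ and $\chi_{2,w}$ are distinct and unramified. If $\rho$ occurs in $\TT(L,\gN)$ with every reordering of $(\chi_1,\chi_2)$, then $\rho$ has finite image.
\end{coro}

\begin{proof}
The character $(x,y) \mapsto \cyc(y)$ of $\calT$ is the one of parallel weight one, with trivial character at $p$. By the Jacquet--Langlands correspondence and Hida's control theorem \cite{Hid,Wil}, each reordering gives the specialization in weight one of an ordinary family of Hilbert cusp forms. Such a specialization is overconvergent \cite{AIP,PS}. We remove the Euler factors at the places dividing $\gN$, which only raises the tame level, and obtain forms $f_J$ as in theorem \ref{gluing}. Hence $\rho$ is attached to a classical form of weight one, and it has finite image by \cite{RT}.
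\end{proof}

Now let $\calS$ be a set of non-CM cusp forms over $L$ of tame level $\gN$, each given with decompositions $\rho_\pi|_{G_{L_w}} = \chi^\pi_{1,w} \oplus \chi^\pi_{2,w}$ for $w \mid p$. Let $\kappa_\pi$ be the character $(x,y) \mapsto \chi_1^\pi(x)\chi_2^\pi(y)$ of $\calT$. A quotient $Q$ of $\calT$ is called \emph{ample} if it is a free $\Zp$-module in which the subgroup $\{(x,x^{-1}) : x \in \OO_w^\times\}$ has nontrivial image for every $w \mid p$.

\begin{theo}\label{thin}
Suppose that there are a character $\eps : \calT \to \OO^\times$ of finite order and an ample quotient $Q$ such that $\eps^{-1}\kappa_\pi$ factors through $Q$ for all $\pi \in \calS$. Then the fibres of $\pi \mapsto \kappa_\pi$ have bounded cardinality, and there exists a nonzero $P \in \OO[\![Q]\!]$ such that $P(\eps^{-1}\kappa_\pi)=0$ for all $\pi \in \calS$.
\end{theo}

\begin{proof}
Put $\Lambda = \OO[\![Q]\!]$, and map it to $\prod_{\pi \in \calS} \Qpbar$ by the characters $\eps^{-1}\kappa_\pi$. By theorem \ref{companion}, each reordering gives a continuous map $\TT(L,\gN) \to \prod_{\pi} \Qpbar$, under which $\OO[\![\calT]\!]$ has the same image as $\Lambda$. Let $R$ be the algebra generated by the images of these finitely many maps. It is reduced and finite over $\Lambda$. Distinct elements of $\calS$ give distinct points of $R$, which proves the first assertion.

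The ring $R$ is compact, hence closed in the product. By Chebotarev's theorem and by class field theory, the $\tr \rho_\pi$, the $\det \rho_\pi$ and the $\chi^\pi_{i,w}$ are the components of continuous $R$-valued functions. We write $\mathrm{t} : G_L \to R$ for the trace and $\chi_{i,w}$ for the local characters.

Choose $g_w = (x_w,x_w^{-1})$ with $x_w \in \OO_w^\times$ whose image $[g_w]$ in $Q$ is nontrivial, and put $P_0 = \prod_w (\eps(g_w)[g_w]-1)$, a nonzero element of $\Lambda$. Let $\eta$ be a character of $Q$ of finite order with $P_0(\eta) \neq 0$, and let $y : R \to \Qpbar$ be a homomorphism above $\eta$. The pseudocharacter $y \circ \mathrm{t}$ is the trace of a semisimple representation $\rho_y$. We claim that $\rho_y$ has finite image.

The characters $y \circ \chi_{1,w}$ and $y \circ \chi_{2,w}$ are trivial on $1+\varpi_w^n\OO_w$ for some $n$. Their ratio is ramified, so they differ at some uniformizer $\varpi'_w$. By \cite[lemma 4.1.2]{CHT}, there is a totally real solvable Galois extension $L'/L$ whose completions above each $w \mid p$ are the abelian extension of $L_w$ with norm group $(\varpi'_w)^{\ZZ}(1+\varpi_w^n\OO_w)$. Over these completions, the two characters are unramified and distinct.

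The base changes to $L'$ of the elements of $\calS$ are cusp forms with a common tame level $\gN'$. Theorem \ref{companion}, applied over $L'$, gives a continuous map $\TT(L',\gN') \to \prod_\pi \Qpbar$ for each reordering over $L'$. It sends the topological generators into $R$, so its image lies in $R$. Composing with $y$, we see that $\rho_y|_{G_{L'}}$ satisfies the hypotheses of corollary \ref{finite}. This proves the claim.

The projective image of a finite subgroup of $\GL_2(\Qpbar)$ is cyclic, dihedral, $A_4$, $S_4$ or $A_5$. Such a subgroup therefore satisfies the law $[g_1^2,g_2^2]^{120}=1$. Let $\gb$ be the ideal of $R$ generated by the elements
\[ \mathrm{t}\left([g_1^2,g_2^2]^{120}\right)-2, \qquad g_1,g_2 \in G_L. \]
By the claim, $y(\gb)=0$ for every $y$ as above.

Let $\gq$ be a prime of $R$ above the zero ideal of $\Lambda$. If $\gb \not\subset \gq$, then the image of $\gb$ in the domain $R/\gq$ contains a nonzero element $P_1$ of $\Lambda$. A nonzero measure on $Q$ cannot vanish on all characters of finite order, so there is such an $\eta$ with $(P_0P_1)(\eta) \neq 0$. It extends to a homomorphism $y : R/\gq \to \Qpbar$, and $y(\gb) \neq 0$, which is impossible. So $\gb$ lies in every such $\gq$. Since $R$ is reduced, $\gb \otimes_\Lambda \operatorname{Frac}\Lambda = 0$, and there is a nonzero $P \in \Lambda$ with $P\gb=0$.

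If $\pi \in \calS$, then the Zariski closure of the image of $\rho_\pi$ contains $\SL_2$, on which $\tr([g_1^2,g_2^2]^{120})$ is not constant. Hence $\gb$ does not vanish at $\pi$, and $P(\eps^{-1}\kappa_\pi)=0$.
\end{proof}

\section{Counting the locally CM newforms}\label{counting}

We now prove the theorems of the introduction, starting with the shape of the local representations.

\begin{lemm}\label{shape}
Let $f$ be a newform over $F$ and let $v \mid p$.
\begin{enumerate}
\item If $f$ is locally CM at $p$, then $\rho_f|_{G_{F_v}}$ is a sum of two characters or is induced from a quadratic extension of $F_v$.
\item If $F_v = \Qp$, if $v$ does not divide the level and if $a_v(f)=0$, then $\rho_f|_{G_{F_v}}$ is induced from $\QQ_{p^2}$.
\end{enumerate}
\end{lemm}

\begin{proof}
An open normal subgroup with abelian image acts through two characters, which are distinct because their weights are. The group $G_{F_v}$ permutes the two eigenlines, which gives (1).

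Part (2) is due to Breuil \cite[proposition 3.1.2]{Bre}. The representation is crystalline and $\phi$ has trace zero on $\dcris$, so $\phi^2$ is a scalar. By weak admissibility, a generator $e$ of the Hodge line is not an eigenvector of $\phi$. In the basis $e,\phi(e)$ we recognize, up to an unramified twist and a Tate twist, the filtered module of the induction of a power of the Lubin--Tate character of $\QQ_{p^2}$, as computed in \cite[proposition 2.3]{Ber}.
\end{proof}

By \cite[lemma 4.1.2]{CHT}, we can fix a totally real solvable Galois extension $L/F$ whose completions above each $v \mid p$ contain all the quadratic extensions of $F_v$. Its degree is even. If $f$ is non-CM and locally CM at $p$, then its base change $\pi$ to $L$ is a non-CM cusp form, and $\rho_\pi$ splits at every $w \mid p$. The tame level of $\pi$ is bounded in terms of that of $f$. Each $\pi$ comes from at most $[L:F]$ newforms, since $\rho_\pi$ determines $\rho_f$ up to a character of $\Gal(L/F)$.

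Put $m_\tau = k_\tau-1$, and let $m_0$ be the value of $m_\tau$ at one fixed embedding. We normalize $\rho_f$ by a Tate twist so that its weights at $\tau$ are $(-m_0 \pm m_\tau)/2$.

\begin{theo}\label{count}
If $\Xi \subset \ZZ^d$ has rank $s \geq 1$, then there are $O(X^{s-1})$ non-CM newforms of level $\gn$, locally CM at $p$, with $m = (m_\tau)_\tau \in \Xi$ and $\max m_\tau \leq X$.
\end{theo}

\begin{proof}
We replace $\Xi$ by its subgroup of finite index of vectors whose coordinates have the same parity. For each of our newforms, choose an ordering of the characters of its base change $\pi$ at each $w \mid p$. Then $\kappa_\pi = \eps_\pi \xi_m$, where $\eps_\pi$ has finite order and
\[ \xi_m(x,y) = \prod_{\tau \in \Sigma} \tau(x)^{(-m_0+e_\tau m_\tau)/2} \, \tau(y)^{(-m_0-e_\tau m_\tau)/2} \]
for some signs $e_\tau$. Here $m_\tau$ depends only on $\tau|_F$. The character $\eps_\pi$ is given by the inertial types of $f$ above $p$, which are finite in number since the level is fixed. After dividing our newforms into finitely many sets, we may assume that $\eps_\pi$ and the signs are constant.

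Write $\OO^\times = \mu \times U$, with $\mu$ finite and $U$ a free $\Zp$-module, and let $\diam{\cdot}$ be the projection onto $U$. After a further finite subdivision, we have $\kappa_\pi = \eps \diam{\xi_m}$ with $\eps$ fixed and of finite order. The map $m \mapsto \xi_m$ is a homomorphism on $\Xi$. Let $Q$ be the image of $\calT$ in $\Hom(\Xi,U)$ under $g \mapsto (m \mapsto \diam{\xi_m(g)})$. If our set is not empty, then $Q$ is ample, because $\xi_m(x,x^{-1}) = \prod_\tau \tau(x)^{e_\tau m_\tau}$ has infinite order on each $\OO_w^\times$ when no $m_\tau$ is zero.

By theorem \ref{thin}, each $m$ occurs a bounded number of times, and the $m$ which occur are zeros of
\[ \ell(m) = \int_Q \diam{\xi_m} \, dP \]
for some nonzero measure $P$ on $Q$. The function $\ell$ extends to $\Xi \otimes \Zp \simeq \Zp^s$. For $a$ large, it is given by a convergent power series on each coset $m'+p^a\Zp^s$.

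None of these series is zero. Otherwise the measure $\diam{\xi_{m'}}P$ would kill the $E$-span of the characters $\diam{\xi_{p^am}}$. That span is an algebra which separates the points of the torsion-free group $Q$. By the $p$-adic Stone--Weierstrass theorem it is dense in the continuous functions on $Q$, and $P$ would be zero.

The zeros of $\ell$ therefore lie in a closed analytic subset of $\Zp^s$ of dimension at most $s-1$. By \cite[th\'eor\`eme 8]{Ser}, such a set meets $O(p^{n(s-1)})$ classes modulo $p^n$. The elements of $\Xi$ whose coordinates lie between $1$ and $X$ are distinct modulo $p^n\Xi$ as soon as $p^n>X$, and the least such $n$ gives the bound.
\end{proof}

Theorem A follows by taking $\Xi = \ZZ \cdot (1,\dots,1)$ and using (2) of lemma \ref{shape}.

\begin{theo}\label{overq}
Up to twists by Dirichlet characters of $p$-power conductor, there are finitely many non-CM elliptic newforms of weight at least $2$ and tame level $N$ which are locally CM at $p$.
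\end{theo}

\begin{proof}
By lemma \ref{shape}, we may fix a quadratic \'etale $\Qp$-algebra $K$ and consider the forms $f$ such that $\rho_f|_{G_{\Qp}}$ is induced from a character $\chi_f$ of $K^\times$. The case $K = \Qp \times \Qp$ is the split one. This set of forms is stable under our twists.

With the orderings given by $\chi_f$, we have $\kappa_\pi = \chi_f \circ \nu$ for a fixed homomorphism $\nu : \calT \to \OO_K^\times$ with open image. If $K$ is a field, $\nu(x,y)$ is the product of the norm of $x$ to $K$ by the conjugate of the norm of $y$. If $K$ is split, it is the pair of the norms of $x$ and $y$ to $\Qp$. For each $w$, the elements $\nu(x,x^{-1})$ with $x \in \OO_w^\times$ form an open subgroup of the group $K^1$ of units of norm $1$. The quotient $Q \simeq \Zp^2$ of $\nu(\calT)$ by its torsion is therefore ample.

Write $Q = Q^- \times Q^+$, where $Q^- \simeq \Zp$ is the kernel of the norm modulo torsion. Choose a splitting of $\nu(\calT) \to Q$. It divides our forms into finitely many sets, on each of which $\kappa_\pi = \eps \kappa^- \kappa^+$ with $\eps$ fixed and $\kappa^\pm$ a character of $Q^\pm$. On one such set, theorem \ref{thin} gives a nonzero $P \in \OO[\![X^-,X^+]\!]$ which vanishes at every $(\kappa^-,\kappa^+)$.

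We may choose the $\chi_f$ compatibly with twisting, since a non-CM form is not a nontrivial twist of itself. Twisting by characters which are trivial on the torsion of $\Zp^\times$ then preserves $\eps$ and $\kappa^-$, and produces infinitely many $\kappa^+$. By the Weierstrass preparation theorem, $P(\kappa^-,X^+)=0$. So $\kappa^-$ is a zero of each coefficient of $P$ as a series in $X^+$, and takes finitely many values.

It follows that $\chi_f|_{K^1}$ takes finitely many values. If two forms give the same value, they have the same weight, and their characters differ on $\OO_K^\times$ by a finite order character of the norm. After a twist they have the same inertial type at $p$, hence the same level. There are finitely many newforms of given weight and level, which proves the theorem.
\end{proof}

\begin{thebibliography}{KPX14}

\bibitem[AIP16]{AIP}
{\scshape F.~Andreatta, A.~Iovita, V.~Pilloni} -- On overconvergent Hilbert modular cusp forms, \emph{Ast\'erisque} \textbf{382} (2016).

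\bibitem[BGV13]{BGV}
{\scshape B.~Balasubramanyam, E.~Ghate, V.~Vatsal} -- On local Galois representations associated to ordinary Hilbert modular forms, \emph{Manuscripta Math.} \textbf{142} (2013).

\bibitem[BC09]{BC}
{\scshape J.~Bella\"iche, G.~Chenevier} -- Families of Galois representations and Selmer groups, \emph{Ast\'erisque} \textbf{324} (2009).

\bibitem[Bgd14]{Bgd}
{\scshape J.~Bergdall} -- Ordinary modular forms and companion points on the eigencurve, \emph{J. Number Theory} \textbf{134} (2014).

\bibitem[Ber11]{Ber}
{\scshape L.~Berger} -- A $p$-adic family of dihedral $(\varphi,\Gamma)$-modules, \emph{Int. J. Number Theory} \textbf{7} (2011).

\bibitem[Bre03]{Bre}
{\scshape C.~Breuil} -- Sur quelques repr\'esentations modulaires et $p$-adiques de $\GL_2(\Qp)$ II, \emph{J. Inst. Math. Jussieu} \textbf{2} (2003).

\bibitem[BE10]{BE}
{\scshape C.~Breuil, M.~Emerton} -- Repr\'esentations $p$-adiques ordinaires de $\GL_2(\Qp)$ et compatibilit\'e local-global, \emph{Ast\'erisque} \textbf{331} (2010).

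\bibitem[BHS19]{BHS}
{\scshape C.~Breuil, E.~Hellmann, B.~Schraen} -- A local model for the trianguline variety and applications, \emph{Publ. Math. IH\'ES} \textbf{130} (2019).

\bibitem[Buz07]{Buz}
{\scshape K.~Buzzard} -- Eigenvarieties, in \emph{$L$-functions and Galois representations}, London Math. Soc. Lecture Note Ser. 320, 2007.

\bibitem[BT99]{BT}
{\scshape K.~Buzzard, R.~Taylor} -- Companion forms and weight one forms, \emph{Ann. of Math.} \textbf{149} (1999).

\bibitem[CS21]{CS}
{\scshape F.~Calegari, N.~Talebizadeh Sardari} -- Vanishing Fourier coefficients of Hecke eigenforms, \emph{Math. Ann.} \textbf{381} (2021); arXiv:2003.07570.

\bibitem[Cas95]{Cas}
{\scshape W.~Casselman} -- \emph{Introduction to the theory of admissible representations of $p$-adic reductive groups}, notes, 1995.

\bibitem[Che04]{Ch1}
{\scshape G.~Chenevier} -- Familles $p$-adiques de formes automorphes pour $\GL_n$, \emph{J. reine angew. Math.} \textbf{570} (2004).

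\bibitem[Che05]{Ch2}
{\scshape G.~Chenevier} -- Une correspondance de Jacquet--Langlands $p$-adique, \emph{Duke Math. J.} \textbf{126} (2005).

\bibitem[CHT08]{CHT}
{\scshape L.~Clozel, M.~Harris, R.~Taylor} -- Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations, \emph{Publ. Math. IH\'ES} \textbf{108} (2008).

\bibitem[CE98]{CE}
{\scshape R.~Coleman, B.~Edixhoven} -- On the semi-simplicity of the $U_p$-operator on modular forms, \emph{Math. Ann.} \textbf{310} (1998).

\bibitem[Con24]{Con}
{\scshape A.~Conti} -- $p$-adic rigidity of eigenforms of infinite slope, arXiv:2403.16918.

\bibitem[Din19]{Din}
{\scshape Y.~Ding} -- Companion points and locally analytic socle for $\GL_2(L)$, \emph{Israel J. Math.} \textbf{231} (2019); arXiv:1602.08859.

\bibitem[GV04]{GV}
{\scshape E.~Ghate, V.~Vatsal} -- On the local behaviour of ordinary $\Lambda$-adic representations, \emph{Ann. Inst. Fourier} \textbf{54} (2004).

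\bibitem[Hid89]{Hid}
{\scshape H.~Hida} -- On nearly ordinary Hecke algebras for $\GL(2)$ over totally real fields, \emph{Adv. Stud. Pure Math.} \textbf{17} (1989).

\bibitem[Hsu19]{Hsu}
{\scshape C.-Y.~Hsu} -- Ramification of Hilbert eigenvarieties at classical points, arXiv:1905.05687.

\bibitem[Kas13]{Kas}
{\scshape P.~Kassaei} -- Modularity lifting in parallel weight one, \emph{J. Amer. Math. Soc.} \textbf{26} (2013).

\bibitem[KPX14]{KPX}
{\scshape K.~Kedlaya, J.~Pottharst, L.~Xiao} -- Cohomology of arithmetic families of $(\varphi,\Gamma)$-modules, \emph{J. Amer. Math. Soc.} \textbf{27} (2014).

\bibitem[Kis03]{Kis}
{\scshape M.~Kisin} -- Overconvergent modular forms and the Fontaine--Mazur conjecture, \emph{Invent. Math.} \textbf{153} (2003).

\bibitem[Liu15]{Liu}
{\scshape R.~Liu} -- Triangulation of refined families, \emph{Comment. Math. Helv.} \textbf{90} (2015).

\bibitem[PS16]{PS}
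{\scshape V.~Pilloni, B.~Stroh} -- Surconvergence, ramification et modularit\'e, \emph{Ast\'erisque} \textbf{382} (2016).

\bibitem[RT83]{RT}
{\scshape J.~Rogawski, J.~Tunnell} -- On Artin $L$-functions associated to Hilbert modular forms of weight one, \emph{Invent. Math.} \textbf{74} (1983).

\bibitem[Sas19]{Sas}
{\scshape S.~Sasaki} -- Integral models of Hilbert modular varieties in the ramified case, deformations of modular Galois representations, and weight one forms, \emph{Invent. Math.} \textbf{215} (2019).

\bibitem[Ser81]{Ser}
{\scshape J.-P.~Serre} -- Quelques applications du th\'eor\`eme de densit\'e de Chebotarev, \emph{Publ. Math. IH\'ES} \textbf{54} (1981).

\bibitem[Ski09]{Ski}
{\scshape C.~Skinner} -- A note on the $p$-adic Galois representations attached to Hilbert modular forms, \emph{Doc. Math.} \textbf{14} (2009).

\bibitem[Wil88]{Wil}
{\scshape A.~Wiles} -- On ordinary $\lambda$-adic representations associated to modular forms, \emph{Invent. Math.} \textbf{94} (1988).

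\end{thebibliography}
\end{document}
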